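# Exponential mixing of measures of maximal entropy for $C^\infty$ three-dimensional flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a $C^\infty$ vector field without zeros on a closed three-manifold, with positive topological entropy. Then every ergodic measure of maximal entropy mixes exponentially, unless its plane field $E^s\oplus E^u$ is smooth and satisfies the Frobenius condition on sets of measure arbitrarily close to one. No uniform hyperbolicity, invariant volume or geometric structure is assumed.

Moreover, the exception does not occur for a $C^\infty$ open and dense set of such vector fields.

## 1. Introduction

An invariant probability measure whose entropy equals the topological entropy is called a *measure of maximal entropy* (MME). Every $C^\infty$ system on a closed manifold has one [New89]. One then wants to know how many there are, how they depend on the system, and how fast they mix.

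For $C^\infty$ surface diffeomorphisms with positive entropy, all three questions have been answered. Buzzi–Crovisier–Sarig proved that there are finitely many ergodic MMEs [BCS22], and that they mix exponentially up to a period [BCS25]. Buzzi–Luo–Yang [BLY24] described their behavior under perturbation.

From now on, $X$ is a $C^\infty$ vector field without zeros on a closed three-manifold $M$. Its flow is $\varphi^t$, and we assume $h:=h_{\rm top}(X)>0$. Zang [Zan25] showed that the ergodic MMEs are finite in number, and Burguet–Luo–Yang [BLY25] obtained uniform Pesin estimates for measures of large entropy. By Ledrappier–Lima–Sarig [LLS16], each ergodic MME is Bernoulli up to a rotation factor.

The speed of mixing is a different problem, because the flow direction is neutral. Even a mixing Axiom A flow may fail to mix exponentially [Rue83]. For Anosov flows, exponential mixing was studied by Dolgopyat [Dol98], Liverani [Liv04] and Tsujii [Tsu18]. Tsujii–Zhang [TZ23] then proved it for the Hölder equilibrium states of all smooth mixing Anosov flows in dimension three, which is the Bowen–Ruelle conjecture in that dimension. For Axiom A flows, Field–Melbourne–Török [FMT07] proved that superpolynomial mixing is open and dense.

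This article treats all smooth three-dimensional flows without fixed points.

### 1.1 Main results

A measure $\mu$ is *exponentially mixing* if, for each Hölder exponent $\beta$, there are $C,\delta>0$ such that
$$\Big|\int f\cdot g\circ\varphi^t\,d\mu-\int f\,d\mu\int g\,d\mu\Big|\le C\|f\|_{C^\beta}\|g\|_{C^\beta}\,e^{-\delta t}\qquad(t\ge0).$$
By Ruelle's inequality, an ergodic MME has an Oseledets splitting $E^s\oplus\mathbb RX\oplus E^u$. The plane field $E^s\oplus E^u$ is a priori only measurable.

**Definition 1.1.** An ergodic MME $\mu$ is *flat* if there are a compact set $K$ with $\mu(K)>0$ and a $C^\infty$ one-form $\vartheta$ on $M$ such that, at every point of $K$,
$$\vartheta(X)=1,\qquad \ker\vartheta=E^s\oplus E^u,\qquad d\vartheta=0 .$$

One can then take $\mu(K)$ arbitrarily close to $1$. Indeed, by ergodicity it suffices to glue pull-backs of $\vartheta$ on finitely many disjoint compact subsets of translates of $K$.

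**Theorem A.** *Let $X$ be a $C^\infty$ vector field without zeros on a closed three-manifold, with positive topological entropy. Every ergodic measure of maximal entropy of $X$ is exponentially mixing or flat.*

The second possibility cannot be omitted, as suspensions with constant roof show. It is, however, exceptional.

**Theorem B.** *Let $\mathcal X$ be a set of $C^\infty$ vector fields on $M$, without zeros and with positive topological entropy, which is stable under multiplication by smooth positive functions. Give it the $C^\infty$ topology. On an open and dense subset of $\mathcal X$, no ergodic MME is flat, and so all ergodic MMEs are exponentially mixing.*

One may take for $\mathcal X$ all such vector fields, those preserving some smooth volume, or the time changes of a single one. The last case includes the smooth time changes of the suspension of any $C^\infty$ surface diffeomorphism with positive entropy.

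### 1.2 Some open problems

We do not prove that a flat measure fails to mix exponentially, and we do not expect this for all $C^\infty$ flows.

**Question.** *If $X$ is real-analytic, does flatness force the strong stable and unstable laminations to be exactly jointly integrable?*

It is also natural to ask for a $C^r$ version of Theorem A in the large entropy setting of [BLY24], and for a version allowing zeros of $X$.

### 1.3 Outline of the proof

1. We represent $\mu$ as a suspension over a countable full shift, with exponential tails. The construction adapts to flows the saturation idea of Climenhaga–Luzzatto–Pesin [CLP22] (see also [Cli18]), using nice sets in the manner of [Riv07].
2. The temporal distance between two nearby unstable curves lies, up to a higher order error, in a finite-dimensional space. This space is spanned by polynomials and one further function, the *template*. This idea comes from [Tsu18, TZ23].
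3. We prove a Fourier decay estimate on that space. It combines Dolgopyat's majorants, arranged as in Dyatlov–Jin [DJ18], with a counting argument of Erdős–Kahane type. It is an anisotropic relative of the flattening theorem of Khalil [Kha23].
4. If the templates of $X$ and $-X$ are both polynomial, Journé's argument shows that $E^s\oplus E^u$ is smooth. Either its curvature vanishes, or Step 3 applies again.

Step 3 needs non-degeneracy in only one direction of time, and no doubling property of the measure. This is what allows Cantor sets and arbitrary ratios of Lyapunov exponents.

### 1.4 Outline of the paper

Section 2 collects what we need on measures of large entropy, and Section 3 builds the inducing scheme. Sections 4 and 5 prove the main reduction, Theorem 4.1. Theorems A and B are deduced in Section 6.

We write $C,c$ for positive constants, and $\lesssim,\asymp$ for estimates up to such constants.

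## 2. Measures of large entropy revisited

### 2.1 Known results

Let $\Phi^t$ be the derivative cocycle on $TM/\mathbb RX\simeq X^\perp$. We write $\lambda^u(\nu),\lambda^s(\nu)$ for its exponents, averaged with respect to $\nu$.

Two ergodic hyperbolic measures are *homoclinically related*, written $\nu\sim\nu'$, if the weak stable manifolds of typical points of each cross transversally the weak unstable manifolds of typical points of the other. This is an equivalence relation [BCL23, Proposition 10.1].

**Theorem 2.1.**

1. ([Yom87, New89]) *If $X_n\to X$ in $C^\infty$ and $X_n$-invariant measures $\nu_n$ converge to $\nu$, then $\limsup h_{\nu_n}(X_n)\le h_\nu(X)$. With the horseshoe theorem [Kat80, LY12], it follows that $h_{\rm top}$ is continuous at $X$.*
2. ([Zan25, Theorem A], [BCL23, Corollary 1.2]) *The number $N_X$ of ergodic MMEs is finite, and homoclinically related MMEs coincide.*
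3. ([BLY25, Theorem D], applied to time-one maps) *For each $\delta>0$ there are $C>0$, $h_0<h$ and a $C^\infty$ neighborhood of $X$ with the following property. Any ergodic measure of entropy larger than $h_0$, for any field in this neighborhood, gives mass larger than $1-\delta$ to the points $z$ such that:*
   - *$\|D\varphi^n|E^s(z)\|$ and $\|D\varphi^{-n}|E^u(z)\|$ are at most $Ce^{-nh/4}$ for $n\ge0$;*
   - *both strong invariant curves of $z$ have length at least $1/C$ on each side of $z$, and along these arcs the tangent at $z'$ is within $C\,d(z,z')$ of the tangent at $z$.*

We call the points in item 3 *$\delta$-good*.

### 2.2 Limits of high entropy measures

**Proposition 2.2.** *Let $X_n\to X$. Let $\nu_n,\nu_n'$ be ergodic for $X_n$, with entropies tending to $h$ and with limits $\nu,\nu'$. Then $\nu$ is an MME and $\lambda^{u/s}(\nu_n)\to\lambda^{u/s}(\nu)$. If $\nu$ and $\nu'$ are not mutually singular, then $\nu_n\sim\nu_n'$ for large $n$.*

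*Proof.* The limits are MMEs by Theorem 2.1(1), and hence are hyperbolic. Suppose that $\delta$-good points $z_n$ converge to a hyperbolic Oseledets regular point $z$. Any limit of $E^s(z_n)$ is exponentially contracted, so it equals $E^s(z)$. The same holds for $E^u$. As $\delta$ is arbitrary, the stable and unstable lifts of $\nu_n$ to the projective bundle converge to those of $\nu$. So the exponents converge.

Along a subsequence, the restrictions of $\nu_n$ and $\nu'_n$ to the $\delta$-good points converge. The limits are dominated by $\nu$ and $\nu'$, and have mass at least $1-\delta$. For small $\delta$ they are not mutually singular, so their supports share a regular point $z$.

Thus both measures charge the good points near $z$. The local weak invariant manifolds of those points have uniform size, and near $z$ they are almost tangent to $E^s(z)\oplus\mathbb RX$ and $E^u(z)\oplus \mathbb RX$. They therefore cross transversally. Since this applies within every subsequence, the proposition follows. ∎

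The next statement is the analogue for flows of [BLY24, Theorems A and B], and it is deduced in the same way.

**Corollary 2.3.** *The function $X\mapsto N_X$ is upper semicontinuous. On any subset where it is locally constant, the ergodic MMEs and their exponents vary continuously.*

*Proof.* Distinct ergodic MMEs of $X_n$ are not homoclinically related, so their limits are mutually singular MMEs of $X$. There are at most $N_X$ of these. If there are exactly $N_X$, they are the ergodic MMEs of $X$. ∎

### 2.3 Regular points

Fix reference numbers $\lambda^u>0>\lambda^s$. Let $\sigma_1\ge\sigma_2$ be the singular values of $\Phi^t_z$. For $t\ge0$, set
$$\Delta^+(z,t)=\max\big(|\log\sigma_1-\lambda^ut|,\ |\log\sigma_2-\lambda^st|\big),\qquad \Delta^-(z,t)=\Delta^+(\varphi^{-t}z,t),$$
$$\operatorname{reg}(z)=\sup_{t\ge0}\big(\max(\Delta^+(z,t),\Delta^-(z,t))-t\big).$$
The function $\operatorname{reg}$ is uniformly Lipschitz along orbits.

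**Lemma 2.4.** *Let $\mu$ be ergodic, with exponents within $1/2$ of $\lambda^u,\lambda^s$. Let $X_n\to X$, and let $\nu_n$ be ergodic for $X_n$ and converge to $\mu$ together with its exponents. Let $U$ be open in a transverse disc, and let $K_0>0$.*

*If $\mu$-typical orbits meet $U\cap\{\operatorname{reg}<K_0\}$, then $\nu_n$-typical orbits meet the corresponding set for $X_n$, with frequency bounded below for large $n$.*

*Proof.* Consider the three functions
$$L^{-1}\log\|\Phi^L\|,\qquad L^{-1}\log\|\Phi^L|E^u\|,\qquad L^{-1}\log|\det\Phi^L|.$$
The first and third are continuous. For large $L$ they are close in $L^1(\mu)$ to $\lambda^u(\mu)$ and $\lambda^u(\mu)+\lambda^s(\mu)$, so the same holds in $L^1(\nu_n)$ for large $n$. The second is bounded by the first and has $\nu_n$-integral $\lambda^u(\nu_n)$. It is therefore also close to $\lambda^u(\mu)$ in $L^1(\nu_n)$.

Apply the maximal inequality to the time-$L$ map and its inverse. Outside a set of arbitrarily small $\nu_n$-measure, all Birkhoff averages of the three functions are within $1/10$ of these constants. The first two Birkhoff sums bound $\log\sigma_1$ from above and below. So on the remaining set, $\Delta^\pm(z,t)<t$ for all $t\ge t_1$, where $t_1$ does not depend on $n$.

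The conditions for $t\le t_1$ are open. Hence, for every open $V\subset M$ and every $K>0$,
$$\liminf_n\nu_n(V\cap\{\operatorname{reg}<K\})\ge\mu(V\cap\{\operatorname{reg}<K\}).$$
Apply this with $K$ slightly smaller than $K_0$, and with $V$ a thin flow box over a relatively compact open subset of $U$. ∎

## 3. An inducing scheme with exponential tails

Fix an ergodic MME $\mu$. After multiplying $X$ by a constant, its exponents satisfy $\lambda^u\ge1000$ and $\lambda^s\le-1000$. We use them as the reference numbers.

Choose $K_0$ and a non-periodic Oseledets regular point $z_0\in\Lambda:=\{\operatorname{reg}<K_0\}$, every neighborhood of which meets $\{\operatorname{reg}<K_0-1\}$ in positive measure. Let $e^u,e^s\in X(z_0)^\perp$ be unit vectors in the Oseledets directions of $\Phi$. Identify $[-1,1]^2$ with the disc
$$Q=\{\exp_{z_0}(\rho xe^u+\rho ye^s)\}.$$
Typical orbits meet $O\cap\Lambda$, where $O=(-\frac18,\frac18)^2$.

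A constant $K_1\ge K_0+2$, depending only on $K_0$ and $z_0$, will be specified in Lemma 3.2. After that $\rho$ is taken small. We write $o(1)$ for quantities tending to $0$ with $\rho$.

### 3.1 Hyperbolic branches

A *return* is a pair $(z,T)\in Q\times(0,\infty)$ with $\varphi^Tz\in Q$. The infimum $T_{\min}$ of the return times tends to infinity as $\rho\to0$. A *branch* is a connected component of the set of returns.

A return is *regular* if $z,\varphi^Tz\in[-\frac14,\frac14]^2$ and
$$\Delta^+(z,t)\le2t+K_1,\qquad\Delta^-(\varphi^Tz,t)\le 2t+K_1\qquad(0\le t\le T).$$

**Lemma 3.1.** *A regular return admits a chain of sections $Q=Q_0,Q_1,\dots,Q_n=Q$, with $n=\lfloor T\rfloor$ and $Q_j$ centered at $\varphi^{jT/n}z$ for $0<j<n$. They are parametrized by $[-1,1]^2$ and have the following properties.*

1. *Up to $o(1)$ in every $C^r$ norm, the transition time from $Q_j$ to $Q_{j+1}$ is constant and the Poincaré map is affine. This affine map sends the orbit of $z$ to itself, and has diagonal linear part $(\lambda_j,\kappa_j)$ with $e^{700}\le|\lambda_j|,|\kappa_j|^{-1}\le\Gamma$. Here $\Gamma$ depends only on $\lambda^u,\lambda^s$.*
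2. *With $m=\min(j,n-j)$, the derivative of the parametrization of $Q_j$ has norm $\lesssim\rho e^{-160m}$, and its inverse has norm $\lesssim\rho^{-1}e^{250m}$.*

*Proof.* Let $s_t$ be the direction most contracted by $\Phi^t_z$. For $t'\in[t,t+1]$, the angle between $s_t$ and $s_{t'}$ is $\lesssim\sigma_2/\sigma_1$. Summing gives
$$\angle(s_t,s_T)\lesssim e^{(\lambda^s-\lambda^u+4)t}.\tag{3.1}$$
The same holds at $z_0$, with $e^s$ in place of $s_T$. For fixed large $t$, the direction $s_t$ is continuous in $z$. So $s_T$ is $o(1)$-close to $e^s$. Likewise, the direction most contracted by $\Phi^{-T}$ at $\varphi^Tz$ is $o(1)$-close to $e^u$.

Let $e_t$ be the image at time $t$ of the horizontal direction at $z$. Let $f_t$ be the preimage at time $t$ of the vertical direction at $\varphi^Tz$. By the transversality just obtained, (3.1) holds with $f_0$ in place of $s_T$. Hence
$$\big|\log\|\Phi^t|e_0\|-\lambda^ut\big|\le6t+C,\qquad\big|\log\|\Phi^t|f_0\|-\lambda^st\big|\le6t+C,\qquad\angle(e_t,f_t)\gtrsim e^{-8t}.$$
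The last estimate follows by comparison with the determinant. The same estimates hold with time counted backward from $T$.

Put $m(t)=\min(t,T-t)$. Transport a vector of length $\rho$ in $e_0$ by $\Phi^t$, and multiply it by $e^{-\lambda^ut-q(t)-200m(t)}$. Here $q$ vanishes on the first third of $[0,T]$, is constant on the last third, and is affine in between. It is chosen so that the final length is $\rho$, which gives $|q'|\le20$. Do the same for $f_0$ with $\lambda^s$.

The resulting vectors have lengths $\rho e^{-200m\pm(40m+C)}$ and make an angle $\gtrsim e^{-8m}$. Use them as frames in the exponential charts. This gives item 2 and the diagonal linear parts.

Derivatives of order $i\ge2$ of the Poincaré maps are $\lesssim\rho^{i-1}e^{(250-160i)m}\lesssim\rho$, and the transition times are estimated similarly. At the two ends, after adjusting signs, the charts differ from $Q$ by a translation up to $o(1)$. ∎

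The usual graph transform applies to any concatenation of such chains. It has rates $e^{\pm600}$ per step, and uniform bounds on all derivatives.

The points that follow a chain form a vertical strip, which is mapped onto a horizontal strip. Both strips have width and slope $o(1)$. These orbits cross the intermediate sections away from their boundaries, so the corresponding returns form an entire branch $w$. We write $F_w:S_w\to U_w$ for the map and $r_w$ for the return time, which is constant up to $o(1)$.

Let $\mathcal B$ be the set of branches containing a regular return. A concatenation of elements of $\mathcal B$ is again a branch.

**Lemma 3.2.** *For a suitable $K_1$, the following statements and their time reversals hold.*

1. *If $w_1,\dots,w_l\in\mathcal B$ and each $S_{w_i}$ meets $\Lambda$, then $\Delta^+(z,t)\le2t+K_1$ for $z\in S_{w_1\cdots w_l}$ and $t\le r_{w_1\cdots w_l}(z)$.*
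2. *If $w,w'\in\mathcal B$, $z\in S_w\cap S_{w'}$, $r_w(z)<r_{w'}(z)$ and $F_wz\in\{|x|\le\frac14\}$, then $S_{w'}\subset S_w$.*

*Proof.* (1) Take $z,z'\in S_w$ with $w\in\mathcal B$. In $Q_j$ their orbits are $O(e^{-600m})$ apart. The images of the horizontal direction along the two orbits differ by $o(1)e^{-500m}$, and so do the preimages of the vertical direction. The stretching factors along these directions have ratio $1+o(1)$.

The parametrization of $Q_j$ has distortion $\lesssim e^{90m}$. Hence $\Phi^t_{z'}=A\,\Phi^t_z\,B$, where $A$ and $B$ are $o(1)$-close to isometries. It follows that $\Delta^+\le t+K_0+1$ on each piece $w_i$.

As in (3.1), on each piece $s_t$ is close to $e^s$ once $t$ exceeds a constant depending only on $K_0,z_0$. So almost horizontal vectors are stretched by at least $\sigma_1/C_0$, with $C_0=C_0(K_0,z_0)$. They are again almost horizontal at the end of the piece. Thus $\log\sigma_1$ is additive up to $\log C_0$ per piece, while the determinant is multiplicative.

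If $t$ lies in the $i$-th piece, we obtain $\Delta^+(z,t)\le t+iK_1$, with $K_1=K_1(K_0,z_0)$. Since $(i-1)T_{\min}\le t$ and $T_{\min}\ge K_1$, the claim follows.

(2) Both $r_w(z)$ and $r_{w'}(z)-r_w(z)$ are at least $T_{\min}$. So the section of the chain of $w'$ nearest to time $r_w(z)$ has diameter $o(\rho)$. Consequently all points of $S_{w'}$ return to $Q$ near $F_wz$, at a time depending continuously on the point. These returns form a connected set, which is contained in $w$. ∎

### 3.2 A nice rectangle

Put $B_w=F_w^{-1}\{|x|<\frac14\}$ for $w\in\mathcal B$. Call a finite family of these sets a *cluster* if its intersection graph is connected.

A cluster is contained in $S_w$, where $w$ is its member with the smallest return time. To see this, remove $w$. By induction, each remaining subcluster lies in some $S_{w'}$, and it meets $B_w$. The return times of $w$ and $w'$ differ by at least $T_{\min}$ at a common point, so Lemma 3.2(2) gives $S_{w'}\subset S_w$.

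Let $J^s$ be the union of $\{|x|<\frac18\}$ and all the clusters meeting it. Then $J^s\subset\{|x|<\frac17\}$, and each $B_w$ that meets $J^s$ is contained in $J^s$. Define $J^u$ symmetrically, and put $R=J^s\cap J^u\supset O$.

Call $w$ *inner* if
$$F_w^{-1}\{|x|<\tfrac14\}\subset J^s\quad\text{and}\quad F_w\{|y|<\tfrac14\}\subset J^u.$$
Concatenations of inner branches are inner. A branch of $\mathcal B$ containing a return from $R$ to $R$ is inner.

### 3.3 The alphabet

Let $P_0$ be the set of inner $w\in\mathcal B$ such that $S_w$ meets $\Lambda$, and let $P_0'$ be the set of those such that $U_w$ meets $\Lambda$. Let $\mathcal G$ consist of the branches that are both a concatenation of elements of $P_0$ and a concatenation of elements of $P_0'$. Let $\mathcal A$ consist of the elements of $\mathcal G$ that are not a concatenation of two elements of $\mathcal G$.

The set $\mathcal A$ is countable, and every element of $\mathcal G$ is a word in $\mathcal A$.

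We write points of $\Sigma=\mathcal A^{\mathbb Z}$ as $(\alpha|\omega)$, with a past $\alpha$ and a future $\omega$, and we denote the shift by $\sigma$. The graph transform gives an unstable curve $\gamma_\alpha=\{y=g_\alpha(x)\}$ and a stable curve $W_\omega=\{x=\ell_\omega(y)\}$. They meet at one point $\pi(\alpha|\omega)$. Put $Z=\pi(\Sigma)$ and $r(\alpha|\omega)=r_{\omega_0}(\pi(\alpha|\omega))$.

Since the letters are inner, $W_{\sigma\omega}$ lies in the closure of $J^s$, and so $W_\omega\subset J^s$. With the symmetric statement, this gives $Z\subset R$.

**Proposition 3.3.** *The map $\pi$ is injective, and $r$ is the first return time to $Z$. For any ergodic measure, typical orbits meet $O\cap\Lambda$ only at points of $Z$.*

*Proof.* We claim that every return $(z,T)$ from $Z$ to $Z$ belongs to a branch of $\mathcal G$.

Write the future of $z$ as $w_1w_2\cdots$ with $w_i\in P_0$, and suppose that $T$ falls in the piece $w_{j+1}$. The return from $F_{w_1\cdots w_j}z$ to $\varphi^Tz$ has both ends in $R$. It is regular, by Lemma 3.2(1) applied to $w_{j+1}$ and to the past of $\varphi^Tz$. So it lies in an inner branch $v\in\mathcal B$.

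Either $v=w_{j+1}$, or $S_{w_{j+1}}\subset S_v$ by Lemma 3.2(2). In both cases $v\in P_0$. Hence $(z,T)$ lies in $w_1\cdots w_jv$, a concatenation of elements of $P_0$. The symmetric argument proves the claim.

A visit to $Z$ during a letter would split that letter into two elements of $\mathcal G$. So $r$ is the first return time. The first return determines the branch, so $\pi$ is injective.

Finally, a return from $O\cap\Lambda$ to itself lies in a branch of $P_0\cap P_0'$. The last assertion follows by Poincaré recurrence. ∎

In particular, the flow with the measure $\mu$ is isomorphic to the suspension, under $r$, of a shift-invariant probability $\nu$ on $\Sigma$. Put $r_a=\min_{S_a}r_a$ for each letter $a$.

**Proposition 3.4.** *There is $h'<h$ such that $\sum_{a\in\mathcal A}e^{-h'r_a}<\infty$.*

*Proof.* Otherwise, along a sequence $T\to\infty$, there are finite sets of $e^{(h-o(1))T}$ letters with $r_a\in[T,T+1]$. Suspend their uniform Bernoulli measures. By Proposition 3.3 and Abramov's formula, we obtain ergodic measures $\nu_T$ with entropy tending to $h$. Both $\nu_T$ and $\mu$ are coded by $\Sigma$, so $\nu_T\sim\mu$.

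Any limit of $\nu_T$ is an MME. If $\mu'$ is one of its finitely many ergodic components, Proposition 2.2 gives $\nu_T\sim\mu'$ for some $T$. Hence $\mu'=\mu$. So $\nu_T$ converges to $\mu$, together with its exponents.

By Lemma 2.4, $\nu_T$-typical orbits meet $O\cap\Lambda$, and therefore $Z$, with frequency bounded below. But they meet $Z$ with frequency at most $1/T$. ∎

Every finite subalphabet gives flow-invariant measures of entropy at most $h$, while $h_\nu(\sigma)=h\int r\,d\nu$. So the locally Hölder, summable potential $-hr$ has zero pressure, and $\nu$ is an equilibrium state for it. Hence $\nu$ is its unique Gibbs measure [MU03, Chapter 2]. In particular:

**(G)** *Conditionally on any past, or on any future, the adjacent letter equals $a$ with probability $\asymp e^{-hr_a}$. These probabilities have uniform exponential tails in $r_a$.*

## 4. The main reduction theorem – setup

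### 4.1 The temporal function

Fix a chain for each letter. For a word $w$, let $|w|$ be its number of letters and $t(w)$ the number of steps in its chain. Then $t(w)$ is comparable to the return time.

Let $\varepsilon(w)$ be the contraction of $F_w$ along stable curves, and $\varepsilon'(w)$ that of $F_w^{-1}$ along unstable curves. By bounded distortion these are well defined and multiplicative, up to bounded factors. They lie between $C^{-1}(2\Gamma)^{-t(w)}$ and $Ce^{-600t(w)}$. The distance between $\gamma_{\alpha w}$ and $\gamma_{\alpha'w}$ is $\lesssim\varepsilon(w)$, and it is $\asymp\varepsilon(w)$ if $\gamma_\alpha,\gamma_{\alpha'}$ are a definite distance apart.

Periodic sequences on different closed orbits have disjoint stable curves and disjoint unstable curves. As $h>0$, there are infinitely many such orbits. We can therefore fix two words $v_0,v_1$ of equal length with $S_{v_0}\cap S_{v_1}=U_{v_0}\cap U_{v_1}=\emptyset$.

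Let $u_\alpha(x)$ be the sum, over all past letters, of the differences between the return times of $(x,g_\alpha(x))$ and $(0,g_\alpha(0))$. Define $s_\omega(y)$ in the same way along $W_\omega$, using the future letters.

The functions $g_\alpha,u_\alpha$ are bounded in every $C^r$ norm. They change by $O(e^{-t(w)})$ in $C^r$ among pasts ending with $w$. The same holds for $\ell_\omega,s_\omega$.

Use coordinates $(x,y,t)\mapsto\varphi^t(x,y)$. The strong unstable curves are $t=-u_\alpha+\text{const}$, and the strong stable curves are $t=s_\omega+\text{const}$. So over $Z$ the plane $E^s\oplus E^u$ is the kernel of $dt+\Theta$, where $\Theta=\Theta_x\,dx+\Theta_y\,dy$ is given by
$$\Theta_x+\Theta_y\,g_\alpha'=u_\alpha',\qquad\Theta_x\,\ell_\omega'+\Theta_y=-s_\omega'.\tag{4.1}$$

Define
$$H(\alpha,\omega)=u_\alpha(x)+s_\omega(y),\qquad (x,y)=\pi(\alpha|\omega).$$
The cross difference $H(\alpha,\omega)-H(\tilde\alpha,\omega)-H(\alpha,\tilde\omega)+H(\tilde\alpha,\tilde\omega)$ is the *temporal distance*. It equals the sum over $j\in\mathbb Z$ of the cross differences of $r\circ\sigma^j$, so it is shift invariant. That is,
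$$H(\tilde\alpha,w\omega)-H(\alpha,w\omega)=H(\tilde\alpha w,\omega)-H(\alpha w,\omega)+\text{const},\tag{4.2}$$
with a constant independent of $\omega$.

Let $\nu_\alpha$ be the conditional law of the future given $\alpha$. By the Gibbs property, $d\nu_{\tilde\alpha}/d\nu_\alpha$ is proportional to $e^{-h(H(\tilde\alpha,\cdot)-H(\alpha,\cdot))}$. It equals $1+O(e^{-t(w)})$ when both pasts end with $w$.

We write $\operatorname{osc}$ for the oscillation of a function of the future.

**Theorem 4.1.** *Assume the following.*

**(N)** *There is $c>0$ such that, for all words $w$ with $\varepsilon(w)$ small enough and all pasts $\alpha,\tilde\alpha$,*
$$\operatorname{osc}\big[H(\alpha v_0w,\cdot)-H(\tilde\alpha v_1w,\cdot)\big]\ge c\,\varepsilon(w).$$

*Then $\mu$ is exponentially mixing.*

### 4.2 Templates

Fix a past $\alpha$, and number the sections of its chain backward by $j\ge0$. Let $\iota_j:[-1,1]\to[-1,1]$ describe, in the coordinate $x$, the inverse dynamics from the unstable curve at level $j$ to the one at level $j+1$. Put $\iota^j=\iota_{j-1}\circ\dots\circ\iota_0$.

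The limit
$$\xi_\alpha=\lim_j\frac{\iota^j-\iota^j(0)}{(\iota^j)'(0)}$$
is the usual linearizing parameter. It is a diffeomorphism onto its image, and it and its inverse are bounded in every $C^r$ norm. In these parameters, at all levels, the maps $\iota_j$ are affine.

Fix an integer $k$ with $e^{600k}\ge10\Gamma$. Let $\mathcal P_\alpha$ be the space of functions $\omega\mapsto P(\xi_\alpha(x))$, where $(x,y)=\pi(\alpha|\omega)$ and $P$ is a polynomial of degree less than $k$. The map $f\mapsto f(w\,\cdot)$ sends $\mathcal P_\alpha$ onto $\mathcal P_{\alpha w}$.

The coefficients of $P$ are bounded, uniformly in $\alpha$, by its values at $k$ fixed futures with disjoint stable curves.

**Lemma 4.2.** *There are $\beta>0$ and functions $\psi_\alpha$ and $\eta_\alpha\asymp1$ on $[-1,1]$, bounded and continuous in $\alpha$ in every $C^r$ norm, with the following property. Define the template*
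$$T_\alpha(\omega)=\psi_\alpha(x)-\eta_\alpha(x)\,\Theta_y(x,y),\qquad(x,y)=\pi(\alpha|\omega).$$
*If $\alpha$ and $\tilde\alpha$ both end with $w$, and $\delta=g_{\tilde\alpha}(0)-g_\alpha(0)$, then*
$$H(\tilde\alpha,\cdot)-H(\alpha,\cdot)\in\delta\,T_\alpha+\mathcal P_\alpha+O(\varepsilon(w)^{1+\beta}).$$

*Proof.* Put $n=t(w)$ and $\varepsilon=\varepsilon(w)$. For $j\le n$, let $\delta_j$ be the difference of the two unstable graphs at level $j$, and $\chi_j$ the difference of their time functions.

Take the points of the two curves at level $j+1$ whose images have the same abscissa $x$. By Taylor's formula, their difference is $\delta_{j+1}(\iota_jx)$ times a smooth function of $x$. Applying the Poincaré map and the transition time gives
$$\delta_j=B_j\cdot\delta_{j+1}\circ\iota_j,\qquad \chi_j=\chi_{j+1}\circ\iota_j+E_j\delta_j+\text{const}.\tag{4.3}$$
Here $B_j,E_j$ are bounded in every $C^r$ norm, and $(2\Gamma)^{-1}\le|B_j|\le e^{-600}$.

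Let $B_j^0,E_j^0$ be these coefficients when the two curves coincide. They depend only on $\alpha$ and are defined for all $j$. Moreover $B_j-B_j^0$ and $E_j-E^0_j$ are $O(e^{-(n-j)})$ in $C^r$.

A convergent infinite product gives functions $\eta_j$ such that $\eta_j=B^0_j\cdot\eta_{j+1}\circ\iota_j$ and $\eta_0(0)=1$, with all derivatives of $\log|\eta_j|$ uniformly bounded. We have $|\eta_j|\lesssim(2\Gamma)^j$ and $|\eta_n|\asymp1/\varepsilon$.

By (4.3), $\delta_j/\eta_j$ is the product of $\delta_n/\eta_n$ and of the ratios $B_i/B_i^0$ for $j\le i<n$. Each factor is composed with the contraction from level $j$ to its own level. So $\delta_j/\eta_j=O(\varepsilon)$ in $C^k$. Each ratio is within $O(e^{-(n-j)})$ of a constant, and the first factor is within $O(\varepsilon e^{-(n-j)})$ of a constant. Hence
$$\delta_j=\eta_j\cdot\big(\delta+O(\varepsilon e^{-n/3})\big)\quad\text{in }C^k,\qquad j\le n/2.\tag{4.4}$$

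Iterating (4.3) gives
$$\chi_0=\chi_n\circ\iota^n+\sum_{j<n}(E_j\delta_j)\circ\iota^j+\text{const}.$$
Let $\partial$ be differentiation with respect to $\xi_\alpha$. In the linearizing parameters, $\iota^j$ is affine with slope $\lesssim e^{-600j}$. So applying $\partial^k$ to the $j$-th term gains a factor $(10\Gamma)^{-j}$.

Define $\psi_\alpha$ by
$$\partial^k\psi_\alpha=\sum_{j\ge0}\partial^k\big[(E_j^0\eta_j)\circ\iota^j\big],$$
with vanishing $(k-1)$-jet at $0$. This series and all its derivatives converge geometrically. In the expression for $\partial^k\chi_0$, the first term and the terms with $j>n/2$ contribute $O(\varepsilon e^{-n/2})$. For the other terms we use (4.4). We obtain
$$\partial^k(\chi_0-\delta\psi_\alpha)=O(\varepsilon e^{-n/3}).$$

Finally, let $(\tilde x,\tilde y)=\pi(\tilde\alpha|\omega)$. Then
$$H(\tilde\alpha,\omega)-H(\alpha,\omega)=\chi_0(x)+[u_{\tilde\alpha}(\tilde x)-u_{\tilde\alpha}(x)]+[s_\omega(\tilde y)-s_\omega(y)].$$
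Up to $O(\varepsilon e^{-n})$, we have $\tilde y-y=\delta_0(x)/(1-g_\alpha'\ell_\omega')$ and $\tilde x-x=\ell'_\omega\cdot(\tilde y-y)$. By (4.1), the two brackets add up to $-\delta_0(x)\Theta_y+O(\varepsilon e^{-n})$.

Take $\eta_\alpha=\eta_0$, and choose $\beta$ so that $e^{-n/3}\lesssim\varepsilon^\beta$. Continuity in $\alpha$ follows from the uniform convergence of the products and series. ∎

Given $\alpha$ and a long suffix $w$ of it, we can choose $\tilde\alpha$ ending with $v_0w$ or with $v_1w$ so that $|\delta|\asymp\varepsilon(w)$. So, modulo $\mathcal P_\alpha$, the template is a limit of the quotients $(H(\tilde\alpha,\cdot)-H(\alpha,\cdot))/\delta$. Its class is therefore independent of the choice of chains. By (4.2), for every word $w$,
$$T_\alpha(w\,\cdot)\in\kappa\,T_{\alpha w}+\mathcal P_{\alpha w}\qquad\text{with }|\kappa|\asymp\varepsilon(w).\tag{4.5}$$

Put $V_\alpha=\mathcal P_\alpha+\mathbb RT_\alpha$.

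**Lemma 4.3.** *One of the following holds.*

- **(a)** *$T_\alpha\in\mathcal P_\alpha$ for all $\alpha$.*
- **(b)** *On a fixed finite set of futures, the distance from $T_\alpha$ to $\mathcal P_\alpha$ is bounded below uniformly in $\alpha$. In this case (N) holds.*

*In both cases, $f\mapsto f(w\,\cdot)$ is an isomorphism from $V_\alpha$ to $V_{\alpha w}$. Moreover, there is a finite set $\mathcal F$ of futures such that, for all $\alpha$, $w$ and $f\in V_\alpha$,*
$$e^{-Ct(w)}\operatorname{osc}f\lesssim\operatorname{osc}f(w\,\cdot)\lesssim e^{-t(w)}\operatorname{osc}f,\qquad\operatorname{osc}f\lesssim\operatorname{osc}_{\mathcal F}f.\tag{4.6}$$

*Proof.* Suppose that $T_{\alpha_1}\notin\mathcal P_{\alpha_1}$. This is witnessed on a finite set $\mathcal F_1$, which we take to contain the $k$ futures fixed above. By continuity, it is witnessed uniformly for all pasts ending with some word $w_1$. By (4.5), it is witnessed on $w_1\mathcal F_1$ uniformly for all pasts. This gives (b). Condition (N) then follows from Lemma 4.2, since $|\delta|\asymp\varepsilon(w)$ for the pasts appearing in (N).

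Use as a basis of $V_\alpha$ the powers of $\xi_\alpha$, together with $T_\alpha$ in case (b). For a suitable finite $\mathcal F$, both $\operatorname{osc}f$ and $\operatorname{osc}_{\mathcal F}f$ are comparable to the norm of the non-constant coefficients of $f$.

The basis functions oscillate by $O(e^{-t(w)})$ on the cylinder $[w]$, which gives the upper bound in (4.6). By (4.5), restriction to $[w]$ has a triangular matrix with bounded entries and with diagonal entries $\gtrsim e^{-Ct(w)}$. This gives the lower bound. ∎

## 5. The main reduction theorem – cancellations

### 5.1 Fourier decay for most frequencies

We regard the elements of $V_\alpha$ as frequencies, with the seminorm $\operatorname{osc}$.

**Proposition 5.1.** *For every $\kappa>0$ there are $C,\delta>0$ with the following property. Let $\alpha$ be a past, let $G$ be a measurable function of the future with $|G|\le1$, and let $R\ge2$. Let $m$ be a probability on $\{f\in V_\alpha:\operatorname{osc}f\le R\}$ giving mass at most $R^{-\kappa}$ to each set of diameter at most $1$. Then*
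$$\int\Big|\int Ge^{if}\,d\nu_\alpha\Big|\,dm(f)\le CR^{-\delta}.$$

*Proof.* We may assume that $R$ is large. Fix a future $\omega_*$. Put $\omega_w=w\omega_*$ and $\|f\|_w=\operatorname{osc}f(w\,\cdot)$.

For an integer $n$, let $\mathcal V$ be the set of prefixes of length $n$ of the elements of $\mathcal F$. By (4.6), there is $c_1\in(0,1)$ such that, for large $n$ and all $w$,
$$\|f\|_{wv}\le\lambda\|f\|_w\quad(|v|=n),\qquad\max_{v,v'\in\mathcal V}|f(\omega_{wv})-f(\omega_{wv'})|\ge c_1\|f\|_w,\tag{5.1}$$
where $\lambda=c_1/100$. Fix such an $n$.

The conditional probabilities $p_v=\nu_\alpha[wv]/\nu_\alpha[w]$ are bounded below for $v\in\mathcal V$, by (G). Let $l=\lceil2\log_2R\rceil$, and let $\eta>0$ be a small constant to be chosen.

*Step 1: majorants.* For words $w$ of length $jn$ with $0\le j\le l$, define
$$I_w(f)=\frac1{\nu_\alpha[w]}\int_{[w]}Ge^{i(f-f(\omega_w))}\,d\nu_\alpha,\qquad I_{w,v}(f)=e^{i(f(\omega_{wv})-f(\omega_w))}I_{wv}(f).$$
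Thus $I_w=\sum_{|v|=n}p_vI_{w,v}$.

Set $M_w=1$ when $j=l$. By descending induction, set
$$\bar M_w=\sum_vp_vM_{wv},\qquad\mathcal R_w=\{f:|I_w(f)|^2\ge(1-\eta^2)\bar M_w(f)\},$$
$$M_w(f)=\bar M_w(f)\exp\big(-\min(\eta^2,\operatorname{dist}_w(f,\mathcal R_w))\big).$$
Here $\operatorname{dist}_w$ refers to the seminorm $\|\cdot\|_w$. We claim that
$$|I_w|^2\le M_w,\qquad|I_w(f)-I_w(f')|\le4\|f-f'\|_w\sqrt{M_w(f)}.\tag{5.2}$$

This is clear for $j=l$. In the inductive step, Cauchy–Schwarz gives $|I_w|^2\le\bar M_w$. This proves the first inequality on $\mathcal R_w$, and outside $\mathcal R_w$ it follows from $1-\eta^2\le e^{-\eta^2}$. For the second inequality,
$$|I_{w,v}(f)-I_{w,v}(f')|\le(1+4\lambda)\|f-f'\|_w\sqrt{M_{wv}(f)}.$$
Sum over $v$, and use Cauchy–Schwarz together with $\bar M_w\le e^{\eta^2}M_w$.

*Step 2: resonant frequencies are sparse.* We have the identity
$$\bar M_w-|I_w|^2=\sum_vp_v\big(M_{wv}-|I_{wv}|^2\big)+\sum_vp_v|I_{w,v}-I_w|^2 .$$
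Let $f\in\mathcal R_w$ and $v\in\mathcal V$. For small $\eta$, the identity shows that $M_{wv}(f)\le2|I_{wv}(f)|^2$. It also shows that the arguments of $I_{w,v}(f)$ and $I_w(f)$ differ by $O(\eta)$.

Now let $f,f'\in\mathcal R_w$ with $d=\|f-f'\|_w\le1$. By (5.2), the arguments of $I_{wv}(f)$ and $I_{wv}(f')$ differ by at most $12\lambda d$. So for $v,v'\in\mathcal V$, the number
$$(f-f')(\omega_{wv})-(f-f')(\omega_{wv'})$$
lies within $24\lambda d+O(\eta)$ of $2\pi\mathbb Z$. Its modulus is at most $1$, so it lies that close to $0$. By (5.1), $d=O(\eta)$.

Let $\mathcal R'_w$ be the $\eta^2$-neighborhood of $\mathcal R_w$. We have proved, with $C_1$ independent of $\eta$, that
$$f,f'\in\mathcal R'_w,\quad\|f-f'\|_w\le\tfrac12\quad\Longrightarrow\quad\|f-f'\|_w\le d_0:=C_1\eta.\tag{5.3}$$

*Step 3: counting.* For a future $\omega$, let $w_j$ be its prefix of length $jn$. Put
$$E(f,\omega)=\{j<l:f\notin\mathcal R'_{w_j}\}.$$
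Unwinding the definition of $M_\emptyset$ gives
$$|I_\emptyset(f)|^2\le\int e^{-\eta^2\#E(f,\omega)}\,d\nu_\alpha(\omega).\tag{5.4}$$

By (4.6), $\|\cdot\|_{w_j}\le K_j\|\cdot\|_{w_{j+1}}$, where $K_j\ge1$ and $\log K_j$ is at most a constant times the duration of the block of letters between $w_j$ and $w_{j+1}$. Fix a small $\epsilon_1>0$. By (G) and the exponential Markov inequality, there is $K_*\ge1$ such that
$$\sum_{j<l:\ K_j>K_*}\log(5K_j)\le\epsilon_1l\tag{5.5}$$
outside a set of futures of probability at most $e^{-cl}$. Now choose $\eta$ so small that $K_*d_0\le\frac12$.

Fix $\omega$ satisfying (5.5), and a set $E\subset\{0,\dots,l-1\}$. We cover $\{f:\operatorname{osc}f\le R,\ E(f,\omega)=E\}$ by subsets of $\|\cdot\|_{w_j}$-diameter at most $d_0$, with $j$ decreasing from $l$ to $0$.

- For $j=l$ one set suffices, since $2R\lambda^l\le d_0$.
- If $j\notin E$ and $K_j\le K_*$, the sets from level $j+1$ still work, by (5.3).
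- Otherwise we split each set into at most $(5K_j)^k$ pieces. This is possible because $V_\alpha$ modulo constants has dimension at most $k$.

Choose $\epsilon_2>0$ so small that $(5K_*)^{k\epsilon_2}\le e^{\epsilon_1}$, and that there are at most $e^{\epsilon_1l}$ sets $E$ with $\#E\le\epsilon_2l$. Then the frequencies with $\#E(f,\omega)\le\epsilon_2l$ are covered by $e^{(k+2)\epsilon_1l}$ sets of diameter at most $1$. If $\epsilon_1$ was chosen small enough in terms of $\kappa$ and $k$, their total $m$-mass is at most $R^{-\kappa/2}$.

Integrating (5.4), we obtain
$$\int|I_\emptyset|^2\,dm\le e^{-cl}+R^{-\kappa/2}+e^{-\eta^2\epsilon_2l},$$
which proves the proposition. ∎

**Proposition 5.2.** *Assume (N). There is $\delta>0$ such that, for large $|b|$ and all measurable $G$ with $|G|\le1$,*
$$\int\Big|\int G(\omega)e^{ibH(\alpha,\omega)}\,d\nu_\alpha(\omega)\Big|\,d\nu(\alpha)\le|b|^{-\delta}.$$

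*Proof.* We may take $b>0$. Choose $\kappa_0>0$ with $(1-\kappa_0)(1+\beta)>1$. Partition the pasts according to their shortest suffix $w$ with $\varepsilon(w)\le b^{-1+\kappa_0}$. This suffix has $O(\log b)$ letters.

If $\varepsilon(w)<b^{-1+\kappa_0/2}$, then one of these letters has duration $\gtrsim\log b$. By (G), this has probability $O(b^{-c})$, and we discard such $w$.

Fix a remaining $w$ and a past $\alpha_w$ ending with it. For $\alpha$ ending with $w$, Lemma 4.2 gives
$$bH(\alpha,\cdot)=bH(\alpha_w,\cdot)+f_\alpha+O(b^{-c}),\qquad f_\alpha\in V_{\alpha_w},\quad\operatorname{osc}f_\alpha\lesssim b.$$
Also $d\nu_\alpha/d\nu_{\alpha_w}=1+O(b^{-c})$. Absorb $e^{ibH(\alpha_w,\cdot)}$ into $G$. By Proposition 5.1, it suffices to show that, conditionally on $w$, the frequency $f_\alpha$ falls in a given set of diameter $1$ with probability $O(b^{-c})$.

Let $Y$ be the corresponding set of pasts. Any two of its elements have temporal functions whose difference has oscillation at most $2/b$.

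Read the past backward from $w$, in blocks of $|v_0|$ letters. Suppose that the word $w'$ read so far satisfies $\varepsilon(w')\ge b^{-1+\kappa_0/4}$. By (N), $Y$ cannot contain both a past ending with $v_0w'$ and a past ending with $v_1w'$. So the next block excludes $Y$ with probability bounded below.

By (G), for small $c'>0$, this lower bound on $\varepsilon(w')$ persists during $c'\log b$ blocks outside an event of probability $O(b^{-c})$. Hence $Y$ has conditional probability $O(b^{-c})$. ∎

### 5.2 Transfer operators

Fix a past $\alpha_0$. Let $y(\alpha,\omega)$ be the second coordinate of $\pi(\alpha|\omega)$, and set
$$U(\alpha|\omega)=s_\omega(y(\alpha,\omega))-s_\omega(y(\alpha_0,\omega)),\qquad\tau=r+U\circ\sigma-U.$$
This is Sinai's reduction: $\tau$ is positive and depends only on the future. For a word $v$ with $N$ letters, the definitions of $u_\alpha$ and $s_\omega$ give the Birkhoff sum
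$$\tau_N(v\omega)=H(\alpha_0v,\omega)+c(v)+c'(\omega)+O(e^{-N}),\tag{5.6}$$
for some functions $c$ and $c'$.

Let $\nu^+$ be the law of the future. Let $L$ be its transfer operator, normalized by $L1=1$, and put $L_sq=L(e^{-s\tau}q)$. These operators act on bounded Lipschitz functions for the metric $e^{-n}$, where $n$ is the number of common initial letters.

By Proposition 3.4, $L_s$ is holomorphic on a half-plane $\operatorname{Re}s>-\delta_0$. We use the following standard facts about Gibbs–Markov maps [AD01]: $L$ has a spectral gap, $L_{ib}$ is quasi-compact or has spectral radius less than $1$, and
$$\operatorname{Lip}(L_{ib}^nq)\le C(1+|b|)\|q\|_\infty+Ce^{-n}\operatorname{Lip}(q).\tag{5.7}$$

**Proposition 5.3.** *Assume (N). On some strip $|\operatorname{Re}s|\le\delta_1$, the operator $(1-L_s)^{-1}$ is meromorphic, with only a simple pole at $0$. Its norm is $O(|s|^C)$ for $|s|\ge1$.*

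*Proof.* Let $|b|$ be large. Put $\|q\|_b=\|q\|_\infty+\operatorname{Lip}(q)/|b|$ and $N=\lceil C_2\log|b|\rceil$, with $C_2$ large. Suppose that $\|q\|_b\le1$ and $|G|\le1$. Writing $v$ for the last $N$ letters of $\alpha$, we have
$$\int G\,L_{ib}^Nq\,d\nu^+=\int G(\omega)\,e^{-ib\tau_N(v\omega)}q(v\omega)\,d\nu(\alpha|\omega).$$

Replace $q(v\omega)$ by $q(v\omega_*)$, use (5.6), and replace $\alpha_0v$ by $\alpha$. The total error is $O(|b|e^{-N})$. Proposition 5.2 then gives $\|L_{ib}^Nq\|_{L^1}\lesssim|b|^{-\delta}$.

The spectral gap of $L$, applied to $|L_{ib}^Nq|$, gives $\|L_{ib}^{2N}q\|_\infty\lesssim|b|^{-\delta}$. Then (5.7) gives
$$\|L_{ib}^{3N}\|_b\lesssim|b|^{-\delta}.\tag{5.8}$$

The function $s\mapsto\log\|L_s^{3N}\|_b$ is subharmonic on a disc of fixed radius about $ib$. It is $O(\log|b|)$ on the disc, and at most $-\delta\log|b|+C$ on the vertical diameter. By the two-constants theorem in each half-disc, $\|L_s^{3N}\|_b\le\frac12$ on a smaller disc of fixed radius. Since $\|L_s\|_b$ is bounded, this gives the polynomial bound for the resolvent.

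It remains to treat bounded $b$. If $b\neq0$ and $1$ is in the spectrum of $L_{ib}$, there is a Lipschitz function $q$ of modulus one with $e^{-ib\tau}q=q\circ\sigma$. Then $q^j$ is fixed by $L_{ijb}$ for all $j$, contradicting (5.8). At $s=0$, the simple leading eigenvalue has derivative $-\int\tau\,d\nu\ne0$. Analytic perturbation theory and compactness complete the proof. ∎

### 5.3 Proof of Theorem 4.1

By mollification it suffices to treat $f,g$ with $\|f\|_{C^1},\|g\|_{C^1}\le1$. Their correlation function $\mathcal C(t)=\int f\cdot g\circ\varphi^t\,d\mu$ is Lipschitz in $t$.

The map $(\alpha|\omega,u)\mapsto\varphi^{u+U(\alpha|\omega)}\pi(\alpha|\omega)$ conjugates the suspension under $\tau$ to our flow. Changing $\alpha$ moves the image along a uniformly contracted strong stable curve.

For $t'>0$, define functions on the one-sided suspension by
$$F(\omega,u)=f(\varphi^{t'+u}\pi(\alpha_0|\omega)),\qquad G(\omega,u)=g(\varphi^{t'+u}\pi(\alpha_0|\omega)).$$
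Their correlation function $\mathcal C'$ differs from $\mathcal C$ by $O(e^{-t'})$, uniformly for $t\ge0$. Their integrals differ from those of $f$ and $g$ by the same amount. On each one-letter cylinder, $F$ is Lipschitz in $\omega$ with constant $O(e^{Ct'})$.

Put $F_s=\int_0^\tau e^{su}F\,du$, and define $G_s$ likewise. As in Pollicott [Pol85], we split the Laplace transform according to the number of roof crossings:
$$\int_0^\infty e^{-st}\mathcal C'(t)\,dt=J(s)+\frac1{\int\tau\,d\nu}\int G_{-s}\cdot(1-L_s)^{-1}L_sF_s\,d\nu^+ .$$
The term $J$ corresponds to no crossing. By Proposition 3.4, near the imaginary axis $J$ is bounded and holomorphic, $G_{-s}$ is bounded in $L^1$, and $L_sF_s$ has Lipschitz norm $\lesssim(1+|s|)e^{Ct'}$.

So the transform extends to a strip $|\operatorname{Re}s|\le\delta_1$. Its only pole there is at $0$, with residue $\int F\int G$, and it is $O(e^{Ct'}|s|^C)$ for $|s|\ge1$.

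Convolve $\mathcal C'1_{t>0}$ with a smooth bump of width $\epsilon$ and integral one. This multiplies the transform by a rapidly decreasing function of $\epsilon s$. Shifting the contour in the inversion formula to $\operatorname{Re}s=-\delta_1$, we find for $t\ge1$
$$\Big|\mathcal C(t)-\int f\,d\mu\int g\,d\mu\Big|\lesssim\epsilon+e^{-t'}+e^{Ct'}\epsilon^{-C}e^{-\delta_1t}.$$
Take $t'=ct$ and $\epsilon=e^{-ct}$ with $c$ small. ∎

## 6. Proof of the main theorems

Our constructions are symmetric under time reversal, and so is exponential mixing. By Lemma 4.3 and Theorem 4.1, $\mu$ is exponentially mixing unless case (a) holds for both $X$ and $-X$.

### 6.1 Polynomial templates

In this subsection we assume that case (a) holds for both.

On $Z\cap\gamma_\alpha$ we have $\Theta_y=(\psi_\alpha-P_\alpha\circ\xi_\alpha)/\eta_\alpha$, for a polynomial $P_\alpha$ that is bounded and continuous in $\alpha$. This formula and the first equation of (4.1) extend $\Theta$ smoothly along the whole of $\gamma_\alpha$. The extensions are bounded and continuous in $\alpha$ in every $C^r$ norm. The same holds along the curves $W_\omega$.

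The derivatives of these extensions in the two transverse directions at $\pi(\alpha|\omega)$ determine a $1$-jet of one-form. Write its exterior derivative as $\Omega(\alpha|\omega)\,dx\wedge dy$. The function $\Omega$ is continuous on $\Sigma$.

For $A>0$, let $\Sigma_A$ be the set of sequences whose $j$-th letter has duration at most $A(1+|j|)^{1/2}$ for all $j\in\mathbb Z$. It is compact, and $\nu(\Sigma_A)>0$ for large $A$, by (G). The next lemma follows Journé's argument [Jou88]; see also [NT07] for Cantor sets.

**Lemma 6.1.** *For each $A$ there is a $C^\infty$ one-form $\vartheta_0$ on $Q$ with the following property. For $z\in\pi(\Sigma_A)$ and every $N$, the extensions of $\Theta$ along all the curves $\gamma_\alpha,W_\omega$ differ from $\vartheta_0$ by $O(d^N)$ on $B(z,d)$. In particular, $\vartheta_0=\Theta$ and $d\vartheta_0=\Omega\,dx\wedge dy$ on $\pi(\Sigma_A)$.*

*Proof.* Two unstable curves are disjoint or equal. Indeed, near a common point, the points of one curve approach the backward orbit of that point at rate $e^{-600j}$. By Lemma 3.1(2), they stay in the sections of the other curve's chain, so they lie on the other curve. The intersection is thus open and closed. The same holds for stable curves.

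Fix $N$ and $z\in\pi(\Sigma_A)$. Use affine coordinates whose axes are tangent to the two curves through $z$. Disjointness and bounded curvature imply that all curves meeting $B(z,d)$ have slope $O(d^{1/2})$ in $B(z,3d)$, relative to the corresponding axis.

Let $\eta>0$ be much smaller than $1/N$. For small $d$, the definition of $\Sigma_A$ provides a suffix $w$ of the past of $z$ and a prefix $w'$ of its future with $\varepsilon(w),\varepsilon'(w')\in[d^{1+\eta},cd]$. We therefore get $N+1$ unstable and $N+1$ stable curves crossing in $B(z,d)$, with mutual distances $\gtrsim d^{1+\eta}$.

Their intersections form a grid in $Z$ that is $O(d^{3/2})$-close to a product grid. So interpolation on it by polynomials of degree at most $N$ in each variable is uniquely possible. The derivatives of order $i$ of such a polynomial on $B(z,3d)$ are bounded by $d^{-i-\eta'}$ times its maximum on the grid. Here and below, $\eta'$ denotes a number that is as small as we wish when $\eta$ is small.

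Let $\phi$ be a coefficient of $\Theta$, and let $\Pi_d$ be its interpolant. Let $M_d\ge1$ bound the $(N+1)$-st derivatives of $\Pi_d$, inside $B(z,3d)$, along all curves meeting $B(z,d)$.

Along a grid curve, $\phi-\Pi_d$ has $N+1$ zeros, so it is $O(M_dd^{N+1})$. Any other curve meeting $B(z,d)$ crosses $N+1$ grid curves at points of $Z$. Lagrange's formula then gives, along every such curve,
$$|\phi-\Pi_d|\lesssim M_d\,d^{N+1-\eta'}.\tag{6.1}$$

Consequently the derivatives of order $i$ of $\Pi_{d/2}-\Pi_d$ are $\lesssim M_dd^{N+1-i-\eta'}$. Its pure derivatives of order $N+1$ vanish. When we differentiate along a curve, its mixed derivatives of order $N+1$ are multiplied by a slope $O(d^{1/2})$. Hence we can take $M_{d/2}=M_d(1+Cd^{1/4})$, and $M_d$ stays bounded along dyadic scales.

The $N$-jets of $\Pi_d$ at $z$ therefore converge to a polynomial $J_z$. By (6.1), $|\phi-J_z|\lesssim d^{N+1-\eta'}$ along the curves in $B(z,d)$, uniformly in $z$.

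If $z,z'\in\pi(\Sigma_A)$ are at distance $d$, comparing $J_z$ and $J_{z'}$ on a grid gives Whitney's compatibility conditions of order $N$. The same comparison shows that the jets for different $N$ are consistent. Whitney's extension theorem gives $\vartheta_0$. ∎

**Lemma 6.2.** *If $\Omega$ does not vanish identically, then (N) holds.*

*Proof.* By continuity, $\Omega$ is nonzero at a periodic sequence, given by a word $w_*$. Let $p$ be the fixed point of $F_{w_*}$, with multipliers of moduli $\lambda>1>\kappa$.

By (4.1), the temporal distance is the integral of the extensions of $\Theta$ around the quadrilateral formed by the four curves. Suppose that this quadrilateral lies in $B(p,d)$. By Lemma 6.1 and Stokes' formula, the modulus of the temporal distance is
$$|\Omega(p)|\cdot\text{Area}+O(d^3).\tag{6.2}$$

Apply this to quadrilaterals shrinking to $p$ with area $\asymp d^2$, and to their images under $F_{w_*}$. The temporal distance is invariant, so $\lambda\kappa=1$.

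Now fix $\alpha,\tilde\alpha,w$ as in (N), and put
$$f_j=H(\alpha v_0ww_*^j,\cdot)-H(\tilde\alpha v_1ww_*^j,\cdot).$$
Consider the quadrilateral with pasts $\alpha v_0ww_*^m$ and $\tilde\alpha v_1ww_*^m$, and with futures $w_*^mv_0^\infty$ and $w_*^mv_1^\infty$. It lies in $B(p,C\lambda^{-m})$ and has area $\asymp\varepsilon(w)\lambda^{-2m}$. By (6.2) and (4.2), for $m$ large depending on $w$,
$$\operatorname{osc}f_{2m}\gtrsim\varepsilon(w)\lambda^{-2m},\tag{6.3}$$
with a constant independent of $w$.

By Lemma 4.2 in case (a), $f_j=P_j+O((\varepsilon(w)\lambda^{-j})^{1+\beta})$ with $P_j\in\mathcal P_{\alpha v_0ww_*^j}$. By (4.2), the polynomial $P_{j+1}-P_j(w_*\cdot)$ has oscillation $O((\varepsilon(w)\lambda^{-j})^{1+\beta})$.

Restricting a polynomial to the cylinder $[w_*^i]$ multiplies its oscillation by at most $C\lambda^{-i}$. Telescoping, we get
$$\operatorname{osc}f_{2m}\lesssim\lambda^{-2m}\Big(\operatorname{osc}f_0+\varepsilon(w)^{1+\beta}\sum_{j\ge0}\lambda^{-\beta j}\Big).$$
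Together with (6.3), this gives $\operatorname{osc}f_0\gtrsim\varepsilon(w)$ when $\varepsilon(w)$ is small. ∎

### 6.2 Proof of Theorem A

Suppose that $\mu$ is not exponentially mixing. Then case (a) holds for both $X$ and $-X$. By Lemma 6.2 and Theorem 4.1, $\Omega\equiv0$.

Take $A$ with $\nu(\Sigma_A)>0$, and let $\vartheta_0$ be given by Lemma 6.1. On a thin flow box over $Q$, consider $\vartheta=dt+\vartheta_0$. It satisfies the three conditions of Definition 1.1 at the Oseledets regular points lying over $\pi(\Sigma_A)$. These points form a set of positive measure. Take a compact subset of positive measure, and cut off $\vartheta$ away from it. Thus $\mu$ is flat. ∎

### 6.3 Proof of Theorem B

**Lemma 6.3.** *In case (b) of Lemma 4.3, $\mu$ is not flat.*

*Proof.* Suppose that it is. By invariance and Fubini's theorem, there are a past $\alpha$ and a set $E$ with $\nu_\alpha(E)>0$ on which $T_\alpha$ is a $C^\infty$ function of $\xi_\alpha$. By martingale convergence, there are arbitrarily long words $w$ for which $E_w=\{\omega:w\omega\in E\}$ has $\nu_{\alpha w}$-measure tending to $1$.

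By Taylor's formula and (4.5), the distance on $E_w$ from $T_{\alpha w}$ to $\mathcal P_{\alpha w}$ is $\lesssim\varepsilon'(w)^k/\varepsilon(w)$. This tends to $0$ by the choice of $k$. By (G), $E_w$ eventually meets any given cylinder. Since the templates are uniformly continuous in $\omega$, this contradicts (b). ∎

The function $N_X$ is integer-valued and upper semicontinuous, so it is locally constant on an open and dense subset of $\mathcal X$. Fix $X$ in this subset. By Corollary 2.3, each ergodic MME $\mu$ of $X$ has a continuation $\mu_Y$ for $Y\in\mathcal X$ near $X$. These continuations are all the ergodic MMEs of $Y$.

It suffices to show, for each $\mu$, that case (b) holds for $\mu_Y$ on an open and dense subset of a neighborhood of $X$.

*The scheme persists.* For $Y$ close to $X$, the construction of Section 3 applies to $\mu_Y$ with the same disc $Q$, reference numbers and constants. Indeed, the geometric estimates use $z_0$ only through a bounded piece of its orbit. Moreover, $\mu_Y$-typical orbits meet $O\cap\Lambda$, by Lemma 2.4.

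Choose two words $v,v'$ that are realized, with positive $\mu$-probability, by returns from $O\cap\Lambda$ to itself, and whose periodic sequences lie on different closed orbits. This is possible because long typical returns contain words that do not occur in $v^\infty$.

For $Y$ near $X$, the continuations of $v$ and $v'$ contain regular returns from $O$ to $O$. By Lemma 2.4, their domains and images meet the set $\Lambda$ of $Y$. So they belong to $\mathcal G$ for $Y$.

*Openness.* Put $\alpha=v^\infty$ and $\omega^i=(v')^{m_i}v^\infty$ for $0\le i\le k$. Choose the integers $m_i$ so that the homoclinic points $z_i=\pi(\alpha|\omega^i)$ lie on distinct non-periodic orbits. Let $\mathcal D(Y)$ be the determinant with rows
$$\big(1,\ \xi_\alpha(x_i),\ \dots,\ \xi_\alpha(x_i)^{k-1},\ T_\alpha(\omega^i)\big),\qquad0\le i\le k,$$
where $x_i$ is the abscissa of $z_i$.

The class of the template does not depend on the chains, so we may compute $\mathcal D$ with fixed chains for $v$ and $v'$. The defining series converge uniformly, so $\mathcal D$ is continuous in $Y$. If $\mathcal D(Y)\ne0$, then case (b) holds.

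*Density.* Fix $Y$. Let $\mathcal W$ be the closure of the backward orbit of $\gamma_\alpha$. The forward orbit of $z_k$ is not contained in $\mathcal W$. Otherwise, uniform backward contraction would put $z_k$ on the closed orbit of $v$.

Choose a small flow box about a point of this forward orbit outside $\mathcal W$. We may assume that the orbit crosses it once, and that it is disjoint from $\mathcal W$ and from the orbits of the other $z_i$. Take a smooth function $\phi$ supported in the box, whose integral along the crossing orbits has nonzero derivative in the stable direction. For small $s$, set $Y_s=Y/(1+s\phi)\in\mathcal X$.

This time change does not alter the Poincaré maps. It also leaves unchanged the functions $\xi_\alpha,\eta_\alpha,u_\alpha,\psi_\alpha$ and the values $T_\alpha(\omega^i)$ for $i<k$. It changes the derivative of $s_{\omega^k}$ at $z_k$ by a nonzero multiple of $s$. By (4.1), the same is true of $T_\alpha(\omega^k)$.

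The corresponding cofactor of $\mathcal D$ is a nonzero Vandermonde determinant. So $\mathcal D(Y_s)$ is a non-constant affine function of $s$, and $\{\mathcal D\ne0\}$ is dense.

By Lemma 6.3 and Theorem A, the proof is complete. ∎
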